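\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,microtype,enumitem}
\usepackage{algorithm,algpseudocode}
\usepackage[hidelinks]{hyperref}
\setlist{itemsep=2pt,topsep=4pt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\up}[1]{{#1}^{\uparrow}}

\title{An Almost Single-Exponential Exact Algorithm\\ for $\cH$-Treewidth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We compute $\cH$-treewidth exactly in time $2^{O(k\log^2k)}n^{O(1)}$ when $\cH$ is the class of bipartite graphs, a class with finitely many forbidden induced subgraphs, or a finite union of such classes. The algorithm is deterministic, uses polynomial space, and returns a decomposition of width at most $k$ whenever one exists. The exact algorithms of Jansen and de Kroon~\cite{JK21} and of Agrawal et al.~\cite{AKL22} are non-uniform and have no explicit dependence on $k$. The single-exponential algorithm of Jansen, de Kroon, and W{\l}odarczyk~\cite{JKW23a} is a $5$-approximation.

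The main ingredient is a list of $k^{O(k)}$ vertex sets, one of which divides the current problem into balanced parts without increasing the width. We find it by growing two separators along the branches of largest boundary in an unknown solution. All other branches have enough spare room to be located by minimum cuts. Consequently only two components from $\cH$ are guessed in each round, although the solution may use many.

We also give a general enumeration hypothesis under which the same algorithm applies to other hereditary classes.
\end{abstract}

\section{Introduction}
\label{sec:intro}

How quickly can one optimally divide a graph into a tree-like part and simple pieces? Let $\cH$ be a hereditary graph class. The \emph{torso} of a set $U\subseteq V(G)$ is obtained from $G[U]$ by making the neighborhood of every component of $G-U$ a clique. The \emph{$\cH$-treewidth} of $G$, introduced by Eiben, Ganian, Hamm, and Kwon~\cite{EGHK21}, is the least treewidth of a torso for which all components of $G-U$ belong to $\cH$. These \emph{base components} may be arbitrarily large and dense.

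The parameter is at most the treewidth and at most the number of vertex deletions needed to reach $\cH$. It therefore combines two standard sources of tractability. Given a decomposition, problems such as odd cycle transversal can be solved by dynamic programming on the torso, together with specialized methods in the base components~\cite{JKW21}. This paper concerns finding the decomposition.

\paragraph{Exact and approximate algorithms.}
Jansen, de Kroon, and W{\l}odarczyk gave fixed-parameter algorithms that find decompositions of width polynomial in the optimum for several classes~\cite{JKW21}. They later obtained a $5$-approximation that is essentially as fast as vertex deletion to $\cH$~\cite{JKW23a}. For bipartite graphs it runs in time $2^{O(k)}n^{O(1)}$.

Exact computation is much less well understood. Jansen and de Kroon proved fixed-parameter tractability for bipartite graphs and for classes with finitely many forbidden induced subgraphs~\cite{JK21}. Agrawal et al.\ extended this to hereditary, union-closed, CMSO-definable classes whose deletion problem is fixed-parameter tractable~\cite{AKL22}. Both results use a non-uniform reduction to unbreakable graphs, and neither bounds the dependence on $k$. This leaves open whether an optimal decomposition can be found nearly as fast as an approximate one. We show that it can for all the classes of~\cite{JK21}.

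\begin{theorem}[Exact $\cH$-treewidth]\label{thm:main}
Let $\cH$ be the class of bipartite graphs, a class defined by finitely many forbidden induced subgraphs, or a finite union of such classes. There is a deterministic polynomial-space algorithm that, given an $n$-vertex graph $G$ and an integer $k\ge0$, runs in time
\[
 2^{O(k\log^2(k+2))}\,n^{O(1)}
\]
and either returns a decomposition witnessing $\cH$-treewidth at most $k$ or correctly reports that none exists. The constants depend only on $\cH$.
\end{theorem}

The theorem does not follow from a reduction to the published treewidth algorithms. Forbidding the one-vertex graph gives ordinary treewidth. Already there, the best published bound known to us is $2^{O(k^2)}n^4$, due to Korhonen and Lokshtanov~\cite{KL23}. It improved the dependence on $k$ in Bodlaender's $2^{O(k^3)}n$ algorithm~\cite{Bod96}.

\paragraph{The general theorem.}
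A \emph{base family} of $G$ is a family $\cB$ of connected vertex sets that is closed under taking connected subsets. We ask for a torso of treewidth at most $k$ such that all components of $G-U$ lie in $\cB$. A \emph{$\lambda$-enumerator} lists $\lambda(p)$ members of $\cB$ containing a given vertex. Every member containing that vertex and having at most $p$ neighbors must be transformable into a listed one by moving its boundary along disjoint paths. Definition~\ref{def:enumerator} makes this precise.

\begin{theorem}[From enumeration to decomposition]\label{thm:general}
Suppose that $\cB$ has a polynomial-time membership test and a $\lambda$-enumerator, and put $p=k+1$. In polynomial space and time
\[
 \bigl(\lambda(p)(p+1)^p\bigr)^{O(\log(p+1))}n^{O(1)},
\]
one can find a set $U$ with all components of $G-U$ in $\cB$, together with a tree decomposition of its torso of width at most $k$, or decide that there is none.
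\end{theorem}

\paragraph{Relation to earlier techniques.}
We work in the local-improvement framework of Korhonen and Lokshtanov~\cite{KL23}, which develops ideas of Bellenbaum and Diestel~\cite{BD02} and of Korhonen~\cite{Kor21}. We adapt their pulling lemma, their improvement step, and their algorithm for few terminal cliques, with proofs that allow base components. Their safe-separator rule goes back to Bodlaender and Koster~\cite{BK06}. Guessing one separator vertex from a small hitting set is also their idea. For finitely defined classes we use an enumeration theorem of Jansen, de Kroon, and W{\l}odarczyk~\cite{JKW23b}. Our bipartite enumerator follows the persistence method of Iwata, Wahlstr\"om, and Yoshida~\cite{IWY16}. The new part is the search for a balanced bag in Sections~\ref{sec:frames} and~\ref{sec:search}.

\paragraph{Organization.}
Section~\ref{sec:approach} explains the argument, and Section~\ref{sec:prelim} fixes the definitions. Section~\ref{sec:moving} contains the operations on decompositions, and Section~\ref{sec:enumerators} constructs the enumerators. Sections~\ref{sec:frames} and~\ref{sec:search} find a balanced bag. Section~\ref{sec:few} handles the bottom of the recursion. We prove both theorems in Section~\ref{sec:global} and discuss their limits in Section~\ref{sec:gap}.

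\section{Our approach and techniques}
\label{sec:approach}

\subsection{Two sources of a quadratic exponent}

Suppose that a decomposition is almost optimal, and let $W$ be a bag with one vertex too many. To remove this bag, it suffices to find a torso of width $k$ such that each remaining component avoids $W$ or lies in $\cB$. The old decomposition can then be reused inside the components that avoid $W$.

This problem has only $k+2$ terminals, but a direct search is expensive for two reasons. Each terminal may lie in its own base component, for which there may be exponentially many choices. Each terminal may also start a branch whose separator grows to size $\Theta(k)$. Either cost gives a quadratic exponent.

We look instead for one bag that divides the terminals in a balanced way. A list of $k^{O(k)}$ candidates and a recursion of depth $O(\log k)$ give the claimed running time.

\subsection{Following the largest boundaries}

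Root an unknown solution at a balanced bag. Descend into the two branches with the largest boundaries, and continue from each into a child with largest boundary. We guess the bottom ends of these two paths. These are the only base components enumerated in a round.

Consider a bag $X$ on one path, the region $A$ just below it on that path, and a side branch $C$ at $X$. Enlarge $C$ to a set $L$ with no larger boundary, without absorbing a terminal or a vertex of $N[A]$. The old and new boundaries fit in a single bag, because
\begin{equation}\label{eq:room}
 |N(C)\cup N(L)|\le |N(A)|+|X\setminus N(A)|=|X|.
\end{equation}
Thus a side branch can be enlarged whatever it contains. Once it is maximal, a fixed path can first leave it at only polynomially many places in $k$. This lets us guess a vertex of the next bag.

We keep one separator for each of the two paths. Minimum cuts move them toward each other without guessing. When neither can move, we add a guessed vertex to the smaller one. The flow between them increases at least once in every two additions, so $O(k)$ additions suffice.

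\subsection{Keeping the two paths stable}

Enlarging a branch on one side can cut into the other side. It could then change which child has the largest boundary and invalidate earlier guesses. We avoid this by choosing the solution to minimize a short sequence of potentials. An enlargement increases none of their terms, so every term stays the same and both paths survive.

The search ends either at a balanced separator or at a separator at least as large as the second-largest boundary at the root. In the latter case, inequality~\eqref{eq:room} applies to all but one branch. At most $k+1$ further guesses then give a balanced set.

\section{Preliminaries and external ingredients}
\label{sec:prelim}

Graphs are finite and simple. We identify a vertex set $C$ with the subgraph it induces, and write $N(C)$ and $N[C]$ for its open and closed neighborhoods. An $S$--$K$ path meets $S$ only in its first vertex and $K$ only in its last. A vertex of $S\cap K$ is a trivial path. An $(S,K)$-separator meets all such paths and may intersect $S\cup K$. Its minimum size is $\kappa(S,K)$. Throughout, $p=k+1$, and $p^{O(\cdot)}$ abbreviates $(p+1)^{O(\cdot)}$.

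\paragraph{Partial decompositions.}
A \emph{partial decomposition} of $G$ is a tree decomposition of the torso of some set $U$. Its bags have size at most $p$ unless stated otherwise. The components of $G-U$ are its \emph{leftovers}. We attach each leftover $C$ to a node whose bag contains $N(C)$. Adding $N[C]$ as a leaf bag there, for every $C$, gives a tree decomposition of $G$, called the \emph{full decomposition}.

Intersecting all bags with a set $R$ gives a partial decomposition of $G[R]$ whose leftovers are subsets of the old ones. A \emph{$\cB$-decomposition} is a partial decomposition with all leftovers in $\cB$.

\paragraph{Instances.}
An \emph{instance} is a connected graph $G$ with $t$ distinct nonempty \emph{terminal cliques}, each of size at most $p$, where $1\le t\le p+1$. Their union is the terminal set $T$. Each clique is \emph{hard} or \emph{soft}. A soft clique is a single vertex lying in no hard clique. The graph is an induced subgraph of the input graph, with edges added inside hard cliques. These edges do not affect sets that avoid the hard cliques, or their neighborhoods.

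A connected set is \emph{allowed} if it avoids $T$, or if it lies in $\cB$ and avoids the hard cliques. Connected subsets of allowed sets are allowed. A \emph{solution} is a partial decomposition whose leftovers are all allowed. Every hard clique lies in a bag of every solution.

A set is \emph{good} if it lies in a bag of some solution. A set $C$ is \emph{resolved} if $G[N[C]]$ has a partial decomposition with allowed leftovers and with $N(C)$ in one bag. By restriction and gluing, $Z$ is good exactly when $|Z|\le p$ and every component of $G-Z$ is resolved.

\paragraph{Exchanges.}
A pair $(L,Y)$ of disjoint sets \emph{covers} a set $C$ if
\[
 N[C]\subseteq L\cup Y,\qquad N(L)\subseteq Y,
\]
and $G[L\cup Y]$ contains $|Y|$ disjoint $Y$--$N(C)$ paths. In particular, $|Y|\le|N(C)|$.

\begin{definition}[Enumerator]\label{def:enumerator}
Fix a vertex $w$ and a vertex set $F$. Let $C\in\cB$ contain $w$ and avoid $F$. Suppose that $(L,Y)$ covers $C$, that $L$ contains $w$ and avoids $F$, and that all components of $L$ lie in $\cB$. Replacing $C$ by the component of $L$ containing $w$ is an \emph{exchange}.

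A \emph{$\lambda$-enumerator}, where $\lambda\ge1$, receives an induced subgraph of the input graph together with $w,F,p$. In time $\lambda(p)n^{O(1)}$ and polynomial space, it lists at most $\lambda(p)$ members of $\cB$ in that subgraph that contain $w$ and avoid $F$. Every such member with at most $p$ neighbors must be transformable into a listed one by a possibly empty sequence of exchanges.
\end{definition}

\begin{lemma}[Minimum boundaries give covers]\label{lem:menger}
Let $C\subseteq L$. If $|N(L)|\le|N(L_0)|$ whenever $C\subseteq L_0\subseteq L$, then $(L,N(L))$ covers $C$.
\end{lemma}
\begin{proof}
Otherwise Menger's theorem gives a set $Z$ with $|Z|<|N(L)|$ that separates $N(C)$ from $N(L)$ in $J=G[N[L]\setminus C]$. Let $L_0$ consist of $C$ and the vertices reachable from $N(C)\setminus Z$ in $J-Z$. Then $C\subseteq L_0\subseteq L$ and $N(L_0)\subseteq Z$, a contradiction.
\end{proof}

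\paragraph{The external enumeration theorem.}
Apart from standard facts about cuts and tree decompositions, we use one published result. It generalizes the bound on Marx's important separators~\cite{Marx06}.

\begin{theorem}[Jansen, de Kroon, and W{\l}odarczyk~\cite{JKW23b}]\label{thm:secluded}
Fix a finite set $\cF$ of graphs. Given $G,w,F,p$, consider the connected sets that contain $w$, avoid $F$, and have no induced subgraph in $\cF$. Call such a set \emph{seclusion-maximal} if every proper superset of this kind has more neighbors. A list of $2^{O(p)}$ sets containing all seclusion-maximal sets with at most $p$ neighbors can be enumerated in time $2^{O(p)}n^{O(1)}$ and polynomial space. The constants depend on $\cF$.
\end{theorem}

\section{Moving boundaries along disjoint paths}
\label{sec:moving}

\subsection{Transfer and replacement}

The first lemma is a form of the pulling lemma of~\cite{KL23}. It only removes vertices from leftovers, so it respects every base family.

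\begin{lemma}[Transfer]\label{lem:transfer}
Consider a solution whose bags have union $U$. Let $Y\subseteq R\subseteq V(G)$. Let $M_y$, for $y\in Y$, be disjoint connected sets that meet $U$ and satisfy $M_y\cap R=\{y\}$. Define
\[
 \pi(X)=\bigl(X\cap(R\setminus Y)\bigr)\cup\{y\in Y:M_y\cap X\ne\varnothing\}.
\]
Then $X\cap R\subseteq\pi(X)$ and $|\pi(X)|\le|X|$. The images of the bags form a partial decomposition of $G[R]$. Each new leftover lies in an old leftover $C$ and has its neighborhood in $\pi(N(C))$. Adjacent bags satisfy $\pi(X)\cap\pi(X')=\pi(X\cap X')$.
\end{lemma}
\begin{proof}
The first two assertions follow from the definition and disjointness. In the full decomposition, the bags meeting a connected set form a subtree. A connected set meeting two adjacent bags also meets their intersection. This proves the connectivity axiom and the last assertion.

The new bags have union $\pi(U)=(U\cap R)\cup Y$, so each new leftover lies in an old one. For an old leftover $C$, every vertex of $N[C]\cap\pi(U)$ lies in $\pi(N(C))$. Indeed, a set $M_y$ meeting both $N[C]$ and $U$ meets $N(C)$. This places the neighborhoods of the new leftovers. It also covers those edges of $G[\pi(U)]$ that occurred only in a leaf bag $N[C]$.
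\end{proof}

\begin{lemma}[Safe separators]\label{lem:safe}
Let $Y$ be a minimum separator between two good sets $S,K$. For every component $C$ of $G-Y$, the graph $G[C\cup Y]$ has a partial decomposition with allowed leftovers and with $Y$ in one bag. Thus $Y$ is good.
\end{lemma}
\begin{proof}
One of the two sets, say $K$, avoids $C$. Take $|Y|$ disjoint $S$--$K$ paths, and let $M_y$ be the subpath from $y\in Y$ to $K$. These subpaths avoid $C$. Apply Lemma~\ref{lem:transfer}, with $R=C\cup Y$, to a solution with $K$ in a bag.
\end{proof}

In a rooted solution, write $X_x$ for the bag at a node $x$. Its \emph{region} $A_x$ consists of the vertices in the bags and leftovers of the subtree at $x$ that are not in the parent bag. The root has region $V(G)$. A \emph{branch} at $x$ is a leftover attached to $x$, or the region of a child together with its subtree.

\begin{lemma}[Replacing a branch]\label{lem:replace}
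Let $C$ be a branch at $x$, and let $(L,Y)$ cover $C$. Remove the branch and apply $\pi$ to the remaining bags, using $R=V(G)\setminus L$ and the paths of the cover. Then $Y\subseteq\pi(X_x)$, and either of the following completes a solution.
\begin{enumerate}[label=(\alph*)]
\item If all components of $L$ are allowed, attach them to $x$ as leftovers.
\item If $C\subseteq L$, the set $L\setminus C$ avoids $T$, and $|N(C)\cup Y|\le p$, give $x$ a new child with bag $N(C)\cup Y$. Attach to it the old branch, restricted to $N[C]$, and the components of $L\setminus N[C]$ as leftovers.
\end{enumerate}
\end{lemma}
\begin{proof}
Every path of the cover ends in $N(C)\subseteq X_x$, so $Y\subseteq\pi(X_x)$. Since $C\subseteq L\cup Y$, all bags in the branch have images inside $\pi(X_x)$, and its leftovers disappear. By Lemma~\ref{lem:transfer}, the other bags give a partial decomposition of $G-L$ with allowed leftovers. In each case we glue to it, along $Y\supseteq N(L)$, a partial decomposition of $G[L\cup Y]$ with allowed leftovers.
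\end{proof}

\begin{lemma}[Comparing boundaries]\label{lem:compare}
Let $X,X'$ be vertex sets. Suppose that there are disjoint connected sets $M_v\ni v$, for $v\in X'$, each meeting $X$. If a component $C'$ of $G-X'$ lies in a component $C$ of $G-X$, then $|N(C')|\le|N(C)|$.
\end{lemma}
\begin{proof}
For $v\in N(C')$, the set $M_v$ meets both $N[C]$ and $X$. It therefore meets $N(C)$.
\end{proof}

\subsection{Where a path leaves a maximal set}

A \emph{saturation of $C$ in $D$} is a set $L$ with $C\subseteq L\subseteq C\cup(D\setminus T)$ that minimizes $|N(L)|$ and, subject to this, is inclusion-maximal. By Lemma~\ref{lem:menger}, the pair $(L,N(L))$ covers $C$. The hitting set in the next lemma does not depend on $C$.

\begin{lemma}[Exit vertices]\label{lem:exit}
Given $D\subseteq V(G)$ and a path $P$ in $D$, one can compute in polynomial time a set $Q(P,D)\subseteq V(P)$ of size at most $|N(D)|+2|T|$ with the following property. If $L$ is a saturation in $D$ of any set and $V(P)\not\subseteq L$, then the first vertex of $P$ outside $L$ lies in $Q(P,D)$.
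\end{lemma}
\begin{proof}
The function
\[
 f(Z)=|N(Z)|+|Z\cap T|=|N[Z]|-|Z\setminus T|
\]
is submodular. Write $P=v_1\cdots v_\ell$. For $0\le j\le\ell$, let $g(j)$ be the minimum of $f(Z)$ over $\{v_1,\ldots,v_j\}\subseteq Z\subseteq D$. These values can be computed by minimum cuts. They are nondecreasing and lie between $0$ and $f(D)\le|N(D)|+|T|$. Let $Q(P,D)$ consist of the terminals on $P$ and the vertices $v_j$ with $g(j)>g(j-1)$.

Suppose that the first vertex $v_j$ outside $L$ is not in this set, and let $Z$ attain $g(j)$. Since $Z\cap L$ contains $v_1,\ldots,v_{j-1}$, we have $f(Z\cap L)\ge g(j-1)=f(Z)$. Hence $f(Z\cup L)\le f(L)$. Removing terminals from a set does not increase $f$, so $L'=L\cup(Z\setminus T)$ satisfies $f(L')\le f(L)$. It has the same terminals as $L$, and thus $|N(L')|\le|N(L)|$. As $v_j\in L'\setminus L$, this contradicts saturation.
\end{proof}

\section{Enumerating base components}
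\label{sec:enumerators}

\begin{lemma}[Finitely many forbidden graphs]\label{lem:finite}
For fixed finite $\cF$, the connected sets with no induced subgraph in $\cF$ have a $2^{O(p)}$-enumerator.
\end{lemma}
\begin{proof}
Use the list of Theorem~\ref{thm:secluded}, discarding sets that are not of the required kind. Given $C$, choose a connected $\cF$-free superset $L$ avoiding $F$ with the fewest neighbors, and then inclusion-maximal. It is seclusion-maximal, so it is listed. If $C\subseteq L_0\subseteq L$, the component of $L_0$ containing $C$ competes in this choice and has its neighborhood in $N(L_0)$. Lemma~\ref{lem:menger} therefore shows that one exchange turns $C$ into $L$.
\end{proof}

The same argument fails for bipartite sets. A long odd cycle has many seclusion-maximal bipartite subsets. An exchange can identify them because it may move the deleted vertex and recolor part of the component.

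\begin{lemma}[Bipartite components]\label{lem:bipartite}
The connected bipartite sets have an $8^p$-enumerator.
\end{lemma}
\begin{proof}
Assume $w\notin F$. The double cover $\widehat G$ has vertices $(v,i)$ for $i\in\{0,1\}$, and edges $(u,i)(v,1-i)$ for $uv\in E(G)$. Let $\sigma$ interchange the two copies of every vertex, and let $\widehat Z$ contain both copies of the vertices of $Z$. For a connected bipartite set $R\ni w$, put $\up R=\{(v,\chi(v)):v\in R\}$, where $\chi$ is its proper coloring with $\chi(w)=0$.

We branch on pairs $(R,Z)$, where $R$ is such a set avoiding $F$ and $Z\subseteq N(R)$. Neighborhoods in the double cover are taken in $\widehat G-\widehat Z$. A set $A$ in this graph is \emph{feasible} if
\[
 \up R\subseteq A,\qquad A\cap\widehat F=\varnothing,\qquad N[A]\cap\sigma\up R=\varnothing.
\]
Let $\varphi(R,Z)$ be the least value of $|N(A)|$ over feasible sets. This is a minimum-cut problem. The pair \emph{matches} a set $C$ as in Definition~\ref{def:enumerator}, with $|N(C)|\le p$, if $R\subseteq C$ and $Z\subseteq N(C)$. In that case $\up C$ is feasible, and
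\begin{equation}\label{eq:phi}
 \varphi(R,Z)\le2(p-|Z|).
\end{equation}

\paragraph{Minimizers are colorings.}
Let $A$ be an inclusion-minimal minimizer. The set $A\setminus N[\sigma A]$ is feasible. The standard inequality
\[
 |N(A\setminus N[A'])|+|N(A'\setminus N[A])|\le|N(A)|+|N(A')|,
\]
applied with $A'=\sigma A$, shows that it is a minimizer too. Thus $A$ avoids $N[\sigma A]$. Minimality also makes $A$ connected. Hence $A=\up{R_1}$ for a connected bipartite set $R_1\supseteq R$ avoiding $F\cup Z$.

\paragraph{Advancing to a minimizer.}
Suppose that $(R,Z)$ matches $C$, and let $\up{R_1}$ be any minimizer of this form. We show that one exchange turns $C$ into a set matched by $(R_1,Z)$.

Lemma~\ref{lem:menger} gives disjoint paths from all vertices of $N(\up{R_1})$ to $N(\up R)$, with all vertices except the first in $\up{R_1}$. For $y\in N(R_1)\setminus Z$, let $M_y$ be the projection to $G$ of the one or two paths starting at copies of $y$. These connected sets are disjoint, because $\up{R_1}$ projects injectively. Put
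\[
 Y=(N(C)\setminus R_1)\cup\{y\in N(R_1)\setminus Z:M_y\cap N(C)\ne\varnothing\},
 \qquad L=(C\cup R_1)\setminus Y.
\]
Consider $y\in N(R_1)\setminus Y$. Its paths end next to $\up R\subseteq\up C$ and avoid all copies of $N(C)$, so they lie in $\up C$. Thus $y\in C$, and its only copy adjacent to $\up{R_1}$ is the one in $\up C$. We can therefore color $L$ properly, using the coloring of $R_1$ on $R_1$ and that of $C$ elsewhere.

Moreover, $N[C]\cup N[R_1]\subseteq L\cup Y$. The vertices of $Y$ have disjoint paths to $N(C)$: use a trivial path for $y\in N(C)$ and a path in $M_y$ otherwise. Hence $(L,Y)$ covers $C$. Since $R_1\subseteq L$ and $Z\subseteq Y$, this is the required exchange.

\paragraph{Branching.}
Start from $(\{w\},\varnothing)$, and discard pairs violating~\eqref{eq:phi}. Call $v\in N(R)\setminus(Z\cup F)$ \emph{addable} if $R+v$ is bipartite. While an addable vertex satisfies $\varphi(R+v,Z)=\varphi(R,Z)$, advance $R$ to a minimal minimizer for $(R+v,Z)$. This is also a minimizer for $(R,Z)$. The step enlarges $R$ and preserves $\varphi$.

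Output $R$ if $N(R)=Z$. Otherwise choose $v\in N(R)\setminus Z$ and branch to $(R,Z+v)$ and, if $v$ is addable, to $(R+v,Z)$. If the current pair matches a set, so does one of these pairs. When $N(R)=Z$, the matched set is $R$ itself.

The first branch decreases $\varphi$ by at most two, and the second increases it. Thus $3(p-|Z|)-\varphi(R,Z)$ decreases in both. For retained pairs it lies between $0$ and $3p$, which proves the bound.
\end{proof}

\section{Extremal frames}
\label{sec:frames}

Fix an instance with a solution. Let $\mu(C)$ be the number of terminal cliques meeting $C$. Different components of $G-Z$ meet different cliques. A set $Z$ is \emph{balanced} if every component $C$ of $G-Z$ has $\mu(C)\le3t/4$. A \emph{terminal component} is a component meeting $T$.

In a rooted solution we now regard each leftover meeting $T$ as a \emph{base leaf} of the tree. It has no bag, and its region is the leftover itself. The solution is \emph{tight} if every component of every region meets $T$, and $X_x\subseteq N[A_x]$ for every bag. In a tight solution, a nonroot bag $X_x$ meets its parent bag in exactly $N(A_x)$.

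\begin{lemma}[Tightening]\label{lem:tight}
In a rooted solution, let $A_x^\circ$ be the union of the terminal components of $A_x$. The bags $X_x\cap N[A_x^\circ]$ form a tight solution with regions $A_x^\circ$. The tree, the root bag, and the base leaves are unchanged. Some regions may be empty.
\end{lemma}
\begin{proof}
We have $N(A_x^\circ)\subseteq N(A_x)\subseteq X_x$. Thus every component of $A_x^\circ\setminus X_x$ has its neighborhood in the new bag. Its terminal components are those of $A_x\setminus X_x$, namely the components of the sets $A_y^\circ$ for the children $y$. Attach the others to $x$ as leftovers. By induction from the leaves, the subtree at $x$ is a partial decomposition of $G[N[A_x^\circ]]$. Since $G$ is connected, the root region remains $V(G)$.
\end{proof}

For the rest of this section we make the following assumption. The other cases are treated in Theorem~\ref{thm:list}.
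\begin{equation}\label{eq:generic}
 \parbox{0.82\textwidth}{A balanced good set exists, and deleting any such set leaves at least two terminal components.}
\end{equation}
Among solutions with a balanced root bag $X$, call one \emph{extremal} if it first minimizes $|X|$ and then
\[
 \Phi_0=\sum_{C\text{ a component of }G-X}|C\cap T|^2
       +\sum_{C\text{ a leftover}}|C\cap T|^2.
\]

\begin{definition}[Frame]
A \emph{frame} is a tight extremal solution in which each child of the root has a nonempty connected region, together with a left and a right path from the root to leaves. The paths begin with two distinct children having the two largest values of $|N(A_y)|$, in either order. Each then always continues to a child with largest $|N(A_y)|$. A frame is \emph{optimal} if it lexicographically minimizes
\[
 \Phi_1=\sum_{y\text{ has a sibling}}|N(A_y)|,
 \qquad
 \Phi_2=\sum_{X_x\text{ a bag on the two paths}}|X_x|.
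\]
\end{definition}

Frames exist. Take an extremal solution, restrict a copy to $N[C]$ for each terminal component $C$ of $G-X$, and attach these copies below $X$. Make the other components leftovers and tighten.

\begin{lemma}[Stability]\label{lem:stable}
Apply Lemma~\ref{lem:replace} to a branch $C$ at a node $x$ of an optimal frame, with $L\cap T\subseteq C$. Suppose that either $C$ is a leftover and case~(a) is used, or $C$ is off the two paths and case~(b) is used. After tightening, the result is an optimal frame with the same two paths. Moreover:
\begin{enumerate}[label=(\roman*)]
\item every child of the root and every base leaf keeps its terminal set;
\item every bag $X_z$ on the paths becomes exactly $\pi(X_z)$;
\item the region of a node on the paths can only shrink, unless the node is $x$, an ancestor of $x$, or the replaced leaf.
\end{enumerate}
\end{lemma}
\begin{proof}
A terminal outside $\pi(X)$ stays below the same child of the root. For a terminal in $L$, this follows from $L\cap T\subseteq C$. For a terminal $y\in Y$, it holds because $M_y$ contains $y$ and avoids $X$. All other terminals keep their positions. Hence the terminals of any component of $G-\pi(X)$ lie in one component of $G-X$. Similarly, the terminals of a new leftover lie in one old leftover.

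It follows that $\pi(X)$ is balanced and that neither sum in $\Phi_0$ increases. Since $|\pi(X)|\le|X|$, extremality forces equality. No terminal set in either sum is therefore divided or reduced. This proves~(i). Each base leaf is replaced by exactly one base leaf, and the children of the root have nonempty connected regions after tightening. The tree is unchanged except for the node inserted in case~(b).

By Lemma~\ref{lem:transfer}, no term of $\Phi_1$ outside the replaced branch increases. The replacement has at most $|Y|\le|N(C)|$ neighbors. In case~(b), the old branch has no sibling below the inserted node, and its internal terms are unchanged. Thus $\Phi_1$ does not increase in any term. Some choice of paths makes the result a frame, so optimality forces equality in every term. The old paths consequently still follow largest boundaries.

Each bag on these paths is now a subset of $\pi(X_z)$, and $|\pi(X_z)|\le|X_z|$. Minimality of $\Phi_2$ proves~(ii). Finally, the regions in~(iii) avoid $L\cup Y$ after the replacement, because these vertices occur at $x$ or in the new branch. All other vertices keep their positions until tightening, which only shrinks regions.
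\end{proof}

\paragraph{Notation along the paths.}
Let $A$ and $B$ be the regions of the root's children on the left and right paths. Let $A_0$ be the region of the last node of the left path if that node is a base leaf, and let $A_0=\varnothing$ otherwise. From bottom to top, list the bags on this path as $X_1,\ldots,X_r,X_{r+1}=X$. The corresponding nonroot regions satisfy
\[
 A_0\subseteq A_1\subseteq\cdots\subseteq A_r=A.
\]
Define $B_j$ and $X_j^*$ in the same way on the right. Put $V_i=N[A_i]$ for $i\le r$, and $V_{r+1}=V(G)\setminus B$. These sets increase with $i$, and $X_i\subseteq V_i$. Every right bag lies in $B\cup X$. Hence, for $1\le i\le r+1$:
\begin{equation}\label{eq:cross}
 \parbox{0.82\textwidth}{A connected set meeting $V_i$ and a right bag meets $X_i$. If $i\le r$, it meets $N(A_i)\subseteq X_i\cap X_{i+1}$.}
\end{equation}

\section{Finding a balanced bag}
\label{sec:search}

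Call a set $C$ \emph{heavy} if $\mu(C)>7t/8$. Deleting any set leaves at most one heavy component. A \emph{splitter} is a good set $Z$ such that the heavy component of $G-Z$, if there is one, is allowed.

\begin{theorem}[Listing splitters]\label{thm:list}
In time $\lambda(p)^2p^{O(p)}n^{O(1)}$ and polynomial space, one can list $\lambda(p)^2p^{O(p)}$ sets of size at most $p$. If the instance has a solution, one of these sets is a splitter.
\end{theorem}

\subsection{States and their certificates}

A \emph{state} is a pair $(S,K)$ of nonempty sets of size at most $p$. Let $D(S,K)$ be the union of the components of $G-(S\cup K)$ that are heavy or have neighbors in both $S\setminus K$ and $K\setminus S$. It contains the interiors of all $S$--$K$ paths.

The algorithm stores only states. For the analysis, a \emph{certificate} consists of an optimal frame, terminals $a\in A$ and $b\in B$, indices $\alpha,\gamma\ge1$, and disjoint connected sets $M_v\ni v$ for $v\in S\cup K$. A component of $G-(S\cup K)$ is \emph{spent} if it meets $\{a,b\}\cup\bigcup_vM_v$. We require:
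\begin{enumerate}[label=(C\arabic*)]
\item $M_v$ meets $X_\alpha$ for every $v\in S$, and meets $X_\gamma^*$ for every $v\in K$;
\item $D(S,K)$ avoids $N[A_{\alpha-1}]\cup N[B_{\gamma-1}]$;
\item every spent component is resolved and is disjoint from $D(S,K)$.
\end{enumerate}
The definition is symmetric in left and right. A spent component is not heavy, and its neighborhood lies in $S$ or in $K$.

In a certified state, both $S$ and $K$ are good. To see this, apply Lemma~\ref{lem:transfer} with $Y=S\cup K$ and with $R$ the complement of the spent components. By~(C1), each of $S,K$ lies in a new bag. Attach the decompositions of the spent components to these two bags.

\begin{lemma}[Initial states]\label{lem:start}
One can list $2^{O(p)}\lambda(p)^2$ states such that, under~\eqref{eq:generic}, one of them is certified.
\end{lemma}
\begin{proof}
Take an optimal frame. If $A_0\ne\varnothing$, choose $a\in A_0\cap T$ and put $F=T\setminus A_0$. By Lemma~\ref{lem:stable}, each exchange for $(a,F)$ gives another optimal frame, whose left base leaf is the exchanged set. We may thus assume that $A_0$ is listed by the enumerator for $(a,F)$.

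Next do the same for a nonempty $B_0$, using $b\in B_0\cap T$ and $F=(T\setminus B_0)\cup N[A_0]$. These exchanges leave $A_0$ unchanged. Indeed, $L$ avoids $N[A_0]$, and $Y$ avoids $A_0$ because each of its vertices is adjacent to $L$ or to the leaf being replaced.

If $A_0\ne\varnothing$, set $S=N(A_0)$ and $\alpha=1$. Otherwise let $\alpha$ be least with $A_\alpha\ne\varnothing$. All children of this node have regions with no neighbors, by the choice of the left path. Since $G$ is connected, these regions are empty. Thus $A_\alpha\cap T\subseteq X_\alpha$, and we take $S=\{a\}$ for a terminal $a\in A_\alpha$. Define $K$ and $\gamma$ symmetrically, and put $M_v=\{v\}$.

The only possible spent components are $A_0$ and $B_0$. They are resolved and not heavy, and their neighborhoods are $S$ and $K$, respectively. Conditions (C1)--(C3) follow. To list the state, try all choices of $a,b$, of the soft terminals in $A_0,B_0$, and of the outputs of the two enumerator calls.
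\end{proof}

\subsection{Sliding and growing}

Suppose that $Y\notin\{S,K\}$ is a minimum $(S,K)$-separator. To \emph{slide} to $Y$, replace $S$ by $Y$ if no heavy component of $G-Y$ meets $S$. Otherwise no heavy component meets $K$, and we replace $K$ by $Y$. Such a separator can be found in polynomial time, by trying each pair of vertices of $S$ and $K$ that it might omit.

\begin{lemma}[Sliding]\label{lem:slide}
A slide preserves $\kappa(S,K)$ and strictly shrinks $S\cup K\cup D(S,K)$. It turns a certified state into a certified state.
\end{lemma}
\begin{proof}
Assume that $S$ is replaced, and write $D=D(S,K)$. Take disjoint $S$--$K$ paths $P_y\ni y$ for $y\in Y$. They show that $\kappa(Y,K)=|Y|$ and $Y\subseteq S\cup K\cup D$. Also $S\cap K\subseteq Y$.

Let $E$ be a component of $D(Y,K)$. The component of $G-Y$ containing $E$ is heavy or meets $K$, so it avoids $S$. Hence $E$ lies in a component $E_0$ of $G-(S\cup K)$. If $E$ is heavy, so is $E_0$. Otherwise $E$ has a neighbor in $K\setminus Y\subseteq K\setminus S$ and a neighbor in $Y\setminus K\subseteq(S\setminus K)\cup D$. In all cases $E_0\subseteq D$. Thus $D(Y,K)\subseteq D$, and the nonempty set $S\setminus Y$ leaves $S\cup K\cup D$.

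Given a certificate, keep its frame, terminals, and indices. For $y\in Y$, let $s$ be the first vertex of $P_y$. The new set $M_y$ is the union of $M_s$, the subpath from $s$ to $y$, and the old $M_y$ if $y\in K$. Keep $M_u$ for $u\in K\setminus Y$. The path interiors lie in $D$, so the new sets are disjoint. Conditions (C1) and (C2) hold.

An old spent component avoids $Y$. If its neighborhood lies in $Y$ or in $K$, it is still a component and satisfies~(C3). Otherwise it is adjacent to $S\setminus Y$. Consequently every other new spent component is a component of $G-Y$ meeting $S$. Such a component is not heavy and has its neighborhood in $Y$. It is resolved by Lemma~\ref{lem:safe}.
\end{proof}

\begin{lemma}[Growing one side]\label{lem:grow}
Suppose that $\kappa(S,K)=|S|$, that $G-S$ and $G-K$ have heavy components $C_S$ and $C_K$, and that $C_S$ meets $K$. In polynomial time one can compute $p^{O(1)}$ vertices, each joined to $K$ by a path in $G-S$. If $(S,K)$ is certified, then $(S+q,K)$ is certified for one of these vertices $q$.
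\end{lemma}
\begin{proof}
Write $D=D(S,K)$. Every component of $D$ has a neighbor in $K\setminus S$. For a heavy component this holds because it is a proper subset of $C_S$. We also have
\begin{equation}\label{eq:mass}
 \mu\bigl(D\cup(K\setminus S)\bigr)>3t/4.
\end{equation}
If $C_K$ avoids $S$, this follows from $C_K\subseteq D$. Otherwise every component of $G-(S\cup K)$ in $C_S\cap C_K$ has neighbors in both $K\setminus S$ and $S\setminus K$, so $C_S\cap C_K\subseteq D$. More than $3t/4$ cliques meet both $C_S$ and $C_K$. A vertex of $C_S$ in such a clique lies in $K\setminus S$ or in $C_K$, which proves~\eqref{eq:mass}.

\paragraph{The candidates.}
The \emph{sources} are the terminals in $D$, together with one neighbor in $D$ of each vertex of $S$ that has one. For every source $z$, fix a path $P_z$ in $D$ from $z$ to a neighbor of $K\setminus S$. List the sources, the vertices of $K\setminus S$, and the vertices of all sets $Q(P_z,D)$.

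\paragraph{The next bag.}
Fix a certificate. Let $i\ge\alpha$ be least such that $V_i$ meets $D$ or meets $M_u$ for some $u\in K\setminus S$. It exists by~\eqref{eq:mass}, since $\mu(B)\le3t/4$. By minimality or by~(C2), the set $D$ avoids $N[A_{i-1}]$.

Every $M_v$ with $v\in S$ meets $X_i$. This is~(C1) if $i=\alpha$. If $i>\alpha$, then $M_v$ meets $V_{i-1}$, and for $v\in K$ we use~\eqref{eq:cross}. For $v\notin K$, the equality $\kappa(S,K)=|S|$ gives a neighbor of $v$ in $D\cup(K\setminus S)$. This neighbor is outside $V_{i-1}$, so $v\notin A_{i-1}$. Hence $M_v$ meets $N(A_{i-1})\subseteq X_i$.

If $V_i$ meets some $M_u$ with $u\in K\setminus S$, then $M_u$ meets $X_i$ by~\eqref{eq:cross}, and we take $q=u$. Assume from now on that it does not. Then $V_i$ meets $D$ and avoids $K\setminus S$.

We claim that $V_i$ contains a source. For $i=r+1$, inequality~\eqref{eq:mass} gives a terminal of $D$ outside $B$. For $i\le r$, tightness gives a path from a vertex of $D\cap N[A_i]$ to a terminal, with all vertices after the first in $A_i$. If the path stays in $D$, its last vertex is a source. Otherwise its first vertex outside $D$ lies in $S\cap A_i$. The source chosen for that vertex belongs to $N[A_i]$.

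\paragraph{Enlarging a side branch.}
Let $z\in V_i$ be a source. If $z\in X_i$, take $q=z$. Otherwise $z$ lies in a branch $C$ at $X_i$ that is off the two paths. Let $L$ be a saturation of $C$ in $D$, and put $Y=N(L)$.

If $C$ has no terminal, it is a leftover, and case~(a) of Lemma~\ref{lem:replace} applies. Otherwise $|N(L)|\le|N(C)|\le|N(A_{i-1})|$. Since $N(C)\cap L\subseteq X_i\cap D$, we get
\[
 |N(C)\cup N(L)|\le|N(A_{i-1})|+|X_i\setminus N(A_{i-1})|\le p,
\]
and case~(b) applies. Lemma~\ref{lem:stable} gives an optimal frame with $N(L)\subseteq X_i$.

The bags on the paths avoided $C$, so they lose only vertices of $D$. By~(C3), each $M_v$ still meets every path bag that it met before. The regions $A_{i-1}$ and $B_{\gamma-1}$ can only shrink, and $a,b$ remain in $A,B$.

If $P_z$ leaves $L$, let $q$ be its first vertex outside $L$. It is listed by Lemma~\ref{lem:exit}. Otherwise let $q\in K\setminus S$ be adjacent to its last vertex. This vertex is outside $L\subseteq C\cup D$. In both cases $q\in N(L)\subseteq X_i$.

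\paragraph{The new certificate.}
In every case, set $\alpha=i$, and put $M_q=\{q\}$ if $q\in D$. Condition~(C1) holds, and in particular $|S+q|\le p$. The spent components are unchanged. A component of $D(S+q,K)$ lies in an old component that is heavy, contains $q$, or has neighbors in both $S\setminus K$ and $K\setminus S$. Thus $D(S+q,K)\subseteq D$, which gives (C2) and (C3).
\end{proof}

\subsection{Completing the bag}

Call $Z$ \emph{ready} if it lies in a balanced good set $X$ such that the components of $G-X$ with more than $|Z|$ neighbors together meet at most $3t/4$ terminal cliques.

\begin{lemma}[When growth stops]\label{lem:stop}
Let $(S,K)$ be certified, with $\kappa(S,K)=|S|$. If $G-S$ has a heavy component $C$ that avoids $K$, then $Z=N(C)$ is ready.
\end{lemma}
\begin{proof}
Take $|S|$ disjoint $S$--$K$ paths. For $v\in Z$, let $M_v^+$ be the union of $M_v$, the path starting at $v$, and the set $M_u$ of its last vertex $u$. These connected sets are disjoint. They avoid $C$, because $C$ is not spent and is a component of $G-S$ avoiding $K$. Each meets a left bag and a right bag, so each meets the root bag $X$. In particular,
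\begin{equation}\label{eq:outside}
 |X\setminus C|\ge|Z|.
\end{equation}

Apply Lemma~\ref{lem:transfer} with $R=N[C]$ and the sets $M_v^+$. The root bag becomes $X'=(X\cap C)\cup Z$. Thus the components of $G-X'$ inside $C$ are resolved. The others are components of $G-Z$, and are resolved because $Z\subseteq S$ is good. Hence $X'$ is good. It is also balanced: its components inside $C$ lie in components of $G-X$, and $\mu(V(G)\setminus N[C])<t/8$.

Write $\{A,B\}=\{E,E'\}$ with $\mu(E)\le t/2$. The good set $X'\setminus E$ is still balanced. Indeed, only vertices of $Z\cap E$ have been removed from $X'$, so every component that changes lies in $E\cup(V(G)\setminus N[C])$. This set meets fewer than $5t/8$ cliques. Minimality of $|X|$ now gives
\[
 |Z\setminus E|\ge|X\setminus C|.
\]
Together with~\eqref{eq:outside}, this shows that $Z\cap E=\varnothing$ and $|Z|=|X\setminus C|$.

The connected set $E$ contains $a$ or $b$, which is outside $C$. Hence $E$ avoids $N[C]$, so $N(E)\subseteq X\setminus C$ and $|N(E)|\le|Z|$. By the choice of the two paths, every terminal component of $G-X$ other than $E'$ has at most $|Z|$ neighbors.

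Components of $G-X'$ outside $C$ have their neighborhoods in $Z$. To those inside $C$, apply Lemma~\ref{lem:compare} with the sets $M_v^+$ and the singletons of $X\cap C$. Every terminal component of $G-X'$ with more than $|Z|$ neighbors therefore lies in $E'$. Since $\mu(E')\le3t/4$, the set $Z$ is ready.
\end{proof}

\begin{lemma}[Completion]\label{lem:complete}
Given an unbalanced set $Z$ of size at most $p$, one can compute $p^{O(1)}$ vertices outside $Z$ in polynomial time. If $Z$ is ready, then $Z+q$ is ready for one of these vertices $q$.
\end{lemma}
\begin{proof}
Let $E$ be the component of $G-Z$ with $\mu(E)>3t/4$. For every ordered pair of terminals in $E$, fix a path $P$ between them in $E$. List $E\cap T$ and all sets $Q(P,E)$.

Let $X$ witness that $Z$ is ready. If $X$ contains a terminal of $E$, take it as $q$. Otherwise readiness gives a terminal component $C\subseteq E$ of $G-X$ with $|N(C)|\le|Z|$. Since $X$ is balanced, $E$ also has a terminal outside $C$.

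Let $L$ be a saturation of $C$ in $E$. One of the fixed paths starts in $C$ and ends outside $L$, so some listed vertex $q$ lies in $N(L)$. As $L$ avoids $Z$,
\[
 |N(C)\cup N(L)|\le|Z|+|X\setminus Z|\le p.
\]
Take a solution rooted at $X$ with one branch for each component of $G-X$. By Lemma~\ref{lem:replace}(b), the set $X'=(X\setminus L)\cup N(L)$ is good. It contains $Z+q$.

Components of $G-X'$ inside $L$ have at most $|Z|$ neighbors and contain only terminals of $C$. Each other component lies in a component of $G-X$ and has no more neighbors, by Lemma~\ref{lem:compare} applied to the paths of the cover and the singletons of $X\setminus N[L]$. Thus $X'$ witnesses that $Z+q$ is ready.
\end{proof}

\begin{algorithm}[tb]
\caption{\textsc{ListSplitters}}
\label{alg:list}
\begin{algorithmic}[1]
\Require An instance. Any branch creating a set $S$, $K$, or $Z$ of size above $p$ is abandoned.
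\For{each soft terminal $w$ and each $F\subseteq T$ containing all hard cliques}
 \State Output $N(R)$ for each set $R$ listed for $(w,F)$ with $|N(R)|\le p$.\label{line:base}
\EndFor
\State \Call{Complete}{$\varnothing$}; run \Call{Search}{$S,K,0$} for each state of Lemma~\ref{lem:start}.
\Procedure{Search}{$S,K,j$}
 \State Slide as long as possible. Rename the two sides so that $|S|\le|K|$.
 \State Output $S$ and $K$. Run \Call{Complete}{$Z$} for every $Z\subseteq S$.
 \If{$j<2p$ and the hypotheses of Lemma~\ref{lem:grow} hold}
  \State Run \Call{Search}{$S+q,K,j+1$} for each of its candidates $q$.
 \EndIf
\EndProcedure
\Procedure{Complete}{$Z$}
 \If{$Z$ is balanced}
  \State Output $Z$.
 \Else
  \State Run \Call{Complete}{$Z+q$} for each candidate $q$ of Lemma~\ref{lem:complete}.
 \EndIf
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:list}]
Use Algorithm~\ref{alg:list}. Both recursions have depth $O(p)$ and branching factor $p^{O(1)}$, which gives the resource bounds. By Lemma~\ref{lem:complete}, a call of \textsc{Complete} on a ready set outputs a balanced good set. Such a set is a splitter. Assume that the instance has a solution.

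\paragraph{No balanced good set exists.}
In any solution, assign each terminal clique to a bag containing it, or to its leftover if it is a soft terminal outside the bags. If no leftover receives more than $t/2$ cliques, the full decomposition has a weighted centroid that is not a leftover leaf. Its bag is balanced. Hence every solution has a leftover with more than $t/2$ soft terminals.

Choose such a leftover $C$, over all solutions, with the fewest terminals. Take $w\in C\cap T$ and $F=T\setminus C$. An exchange gives another solution by Lemma~\ref{lem:replace}(a). Its leftover with more than $t/2$ soft terminals meets $C$, so it is a component of $L$. By minimality it contains all terminals of $C$, including $w$. Repeating this argument, some listed set $R$ is such a leftover. Line~\ref{line:base} outputs the splitter $N(R)$.

\paragraph{A balanced good set exists.}
If one of these sets leaves at most one terminal component, then $\varnothing$ is ready. Otherwise~\eqref{eq:generic} holds, and some initial state is certified. Follow certified states using Lemmas~\ref{lem:slide} and~\ref{lem:grow}.

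After sliding, every minimum separator equals $S$ or $K$, so $\kappa(S,K)=|S|$. If $G-S$ or $G-K$ has no heavy component, we output a splitter. If the heavy component of $G-S$ avoids $K$, Lemma~\ref{lem:stop} gives a ready subset of $S$. In the remaining case, Lemma~\ref{lem:grow} gives a certified state $(S+q,K)$.

It remains to bound the number of additions. Every separator of the new state separates the old state, and $S$ does not separate $q$ from $K$. Thus $\kappa$ increases, unless $|S|=|K|$ and $K$ is now the only minimum separator. In that case no slide is possible. The next addition is made to $K$ and increases $\kappa$. Since $1\le\kappa\le p$, a splitter is found within $2p$ additions.
\end{proof}

\section{Instances with few terminal cliques}
\label{sec:few}

For hard cliques, the next proposition follows the branching method of~\cite{KL23}. We include a proof because we need to decide exactly whether a solution exists.

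\begin{proposition}[At most eight cliques]\label{prop:few}
If $t\le8$, one can find a solution or decide that none exists in time $\lambda(p)^8p^{O(p)}n^{O(1)}$ and polynomial space.
\end{proposition}
\begin{proof}
First remove the soft terminals one at a time. For a soft terminal $w$, one branch declares it hard. The other branches take a set $R$ listed for $w$, with $F$ the union of the hard cliques. If $R=V(G)$, one empty bag is a solution. Otherwise delete $R$, make $N(R)$ a hard clique, and drop the soft cliques in $N[R]$. Branches with a clique larger than $p$ are abandoned.

If a solution has $w$ in a leftover, exchanges and Lemma~\ref{lem:replace}(a) turn that leftover into a listed set. Conversely, $R$ can be attached as a leftover to a solution of the reduced instance. We thus obtain at most $(\lambda(p)+1)^8$ instances, each with at most eight cliques $K_1,K_2,\ldots$, all hard. In each, apply the first possible rule below.
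\begin{enumerate}[label=(\arabic*)]
\item Drop a clique contained in another. If $|T|\le p$, return the single bag $T$.
\item Suppose that a minimum $(K_i,K_j)$-separator $Y$, with $i\ne j$, disconnects $G$. For each terminal component $C$ of $G-Y$, solve $G[C\cup Y]$ with the cliques meeting $C$ and the new hard clique $Y$. Glue the solutions along $Y$.
\item Branch over $p^{O(1)}$ pairs $(i,q)$, specified below, and replace $K_i$ by the hard clique $K_i+q$.
\end{enumerate}
Rule~(2) is correct by Lemma~\ref{lem:safe}. To test it, try all nonadjacent pairs $u,v$ and look for a separator of size $\kappa(K_i,K_j)$ between $K_i+u$ and $K_j+v$ that avoids $u,v$. If the rule does not apply, every minimum separator between two cliques equals one of them and leaves a connected graph.

\paragraph{A correct branch.}
Suppose that rule~(3) is reached, and take a solution with the fewest nodes. It has at least two, because $|T|>p$. Every leaf bag contains a terminal that occurs in no other bag; otherwise the leaf could be deleted. Choose such terminals $v,v'$ in two leaves. Let $K_i\ni v$ and $K_j\ni v'$ be terminal cliques, named so that $|K_i|\le|K_j|$. Each lies in its own leaf bag, so $v\notin K_j$ and $v'\notin K_i$.

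The set $K_i$ is a minimum $(K_i,K_j)$-separator. Hence $D=V(G)\setminus K_i$ is connected, and $v$ has a neighbor in $D$. For every possible choice of $i,v,v'$, the algorithm fixes such a neighbor $z$ and a path $P$ in $D$ from $z$ to $v'$. It tries each $q\in\{z\}\cup Q(P,D)$.

If $z$ lies in the leaf bag containing $v$, then $q=z$ preserves solvability. Otherwise $z$ lies in a leftover $C$ attached to this bag. Replace $C$ by a saturation $L$ in $D$, using Lemma~\ref{lem:replace}(a). The new bag contains $K_i\cup N(L)$. Since $v'\notin L$, Lemma~\ref{lem:exit} gives a candidate in $N(L)$. Thus some branch preserves solvability and enlarges a clique that is not the unique largest. Call such a branch \emph{correct}.

\paragraph{The number of branchings.}
Put $\Lambda=\sum_{i<j}\kappa(K_i,K_j)\le28p$. No rule increases the number of cliques, since a component in rule~(2) avoids $K_i$ or $K_j$. While this number stays the same, $\Lambda$ does not decrease. This is clear for rule~(3). In rule~(2), exactly one clique avoiding $C$ is replaced by $Y$. Paths to that clique can be stopped at $Y$, and paths between other cliques can be shortcut through the clique $Y$.

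A correct branch increases $\Lambda$ if some $K_l$ is larger than $K_i$. In that case $K_i$ was the only minimum $(K_i,K_l)$-separator, and it does not separate $q$ from $K_l$. Otherwise $K_i+q$ becomes the unique largest clique. If neither $\Lambda$ nor the number of cliques changes, then every minimum separator was already minimum before, so rule~(2) still does not apply. The next correct branch then increases $\Lambda$.

It therefore suffices to allow $16(28p+1)$ uses of rule~(3) on each recursion path. Let $\nu(G)$ be one plus the number of nonadjacent vertex pairs. The instances in rule~(2) have total $\nu$ at most $\nu(G)$, and each has fewer vertices. The recursion has $\nu(G)p^{O(p)}$ leaves and polynomial depth.
\end{proof}

\section{The general-graph algorithm}
\label{sec:global}

\subsection{Balanced recursion}

\begin{proposition}[Solving an instance]\label{prop:solve}
One can find a solution of an instance, or decide that none exists, in time $\bigl(\lambda(p)(p+1)^p\bigr)^{O(\log(p+1))}n^{O(1)}$ and polynomial space.
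\end{proposition}
\begin{proof}
For $t\le8$, use Proposition~\ref{prop:few}. Otherwise try every set $Z$ of Theorem~\ref{thm:list}, skipping those that leave a heavy component which is not allowed. Allowed components of $G-Z$ are resolved. For each other component $C$, recursively solve $G[N[C]]$ with the terminal cliques meeting $C$ and the new hard clique $N(C)$. This instance has a solution exactly when $C$ is resolved.

If all calls succeed, glue their solutions at the bag $Z$. If the original instance has a solution, they all succeed for a splitter. Each candidate causes at most $t$ calls, and each call has at most $7t/8+1\le71t/72$ cliques. The recursion depth is therefore $O(\log(p+1))$.
\end{proof}

\subsection{Removing an oversized bag}

The last ingredient extends the improvement lemma of~\cite{KL23} to base families.

\begin{lemma}[Improvement]\label{lem:improve}
Let $G$ be connected, and let $\mathcal D$ be a $\cB$-decomposition with bags of size at most $p+1$. Let $W$ be a bag of size $p+1$. Given a solution of the instance whose terminals are the vertices of $W$, all soft, one can compute in polynomial time a $\cB$-decomposition with bags of size at most $p+1$ and with fewer bags of that size.
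\end{lemma}
\begin{proof}
Root the full decomposition of $\mathcal D$ at $W$, and write $W_x$ for its bags. Let $d(v)$ be the least depth of a bag containing $v$. Give $v$ the weight $\omega(v)=M+d(v)$, where $M=1+n\max_vd(v)$. A smaller set always has smaller weight.

\paragraph{Normalize the solution.}
Suppose that a leftover $C$ avoids $W$ and has a superset $L$ avoiding $W$ with $\omega(N(L))<\omega(N(C))$. Find such an $L$ of minimum boundary weight by a minimum cut. It also has minimum boundary size, so Lemmas~\ref{lem:menger} and~\ref{lem:replace}(a) apply. The union $U$ of the bags becomes $(U\setminus N[L])\cup N(L)$. Its weight decreases, because $N(C)\subseteq U\cap N[L]$. After polynomially many steps, no such leftover remains.

\paragraph{Decompose the leftovers.}
Leftovers meeting $W$ already lie in $\cB$. Let $C$ be any other leftover. Let $J_x$ be the set of vertices that occur only strictly below $x$ in the full decomposition of $\mathcal D$. On a copy of its tree, use the bags
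\[
 W_x^C=(W_x\cap N[C])\cup(J_x\cap N(C)).
\]
This restricts the decomposition to $N[C]$ and extends every vertex of $N(C)$ up to the root. It is a tree decomposition of $G[N[C]]$ with root bag $N(C)$. Omit the copies of the leftover leaves. The resulting leftovers are connected subsets of leftovers of $\mathcal D$, so they lie in $\cB$. Attach this decomposition to the solution in place of $C$.

The set $C\cup J_x$ avoids $W$, and
\[
 N(C\cup J_x)\subseteq(N(C)\setminus J_x)\cup(W_x\setminus N[C]).
\]
Normalization gives $\omega(J_x\cap N(C))\le\omega(W_x\setminus N[C])$. Every vertex of $J_x$ is strictly heavier than every vertex of $W_x$. Hence either $|W_x^C|<|W_x|$, or $W_x^C=W_x\subseteq N[C]$.

A bag of size $p+1$ contained in $N[C]$ must meet $C$, since $|N(C)|\le p$. It is therefore copied at full size for at most one leftover. The bag $W$ is never copied at full size.
\end{proof}

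\begin{proof}[Proof of Theorem~\ref{thm:general}]
Treat the components of $G$ separately, and use iterative compression~\cite{RSV04}. Order the vertices of a component so that every prefix is connected. Given a $\cB$-decomposition of one prefix, add the next vertex to all its bags.

While a bag $W$ has size $p+1$, apply Proposition~\ref{prop:solve} with soft terminal set $W$. If there is no solution, reject. This is correct because a $\cB$-decomposition of $G$ with bags of size at most $p$ would restrict to a solution. Otherwise apply Lemma~\ref{lem:improve}.

After each step, contract tree edges whose bags are nested. This keeps at most $n$ nodes and creates no oversized bag. There are $O(n^2)$ calls to Proposition~\ref{prop:solve} in total.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\cB$ consist of the connected vertex sets inducing a graph in $\cH$. Membership can be tested in polynomial time. Lemmas~\ref{lem:finite} and~\ref{lem:bipartite} give enumerators with $\lambda(p)=2^{O(p)}$. For a finite union of classes, concatenate their lists; an exchange for one class is also an exchange for the union. Apply Theorem~\ref{thm:general}.
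\end{proof}

A base family may also depend on vertex labels. This gives an exact algorithm for the torso version of treewidth on annotated graphs; see~\cite{DHM26} for torso parameters.

\begin{corollary}[Annotated graphs]
Given $G$, an arbitrary set $R\subseteq V(G)$, and $k$, one can decide in time $2^{O(k\log^2(k+2))}n^{O(1)}$ whether some $U\supseteq R$ has a torso of treewidth at most $k$.
\end{corollary}
\begin{proof}
Let $\cB$ consist of the connected sets avoiding $R$. Use Lemma~\ref{lem:finite} with $\cF=\varnothing$, adding $R$ to the set $F$ in every call.
\end{proof}

\section{The remaining gap}
\label{sec:gap}

Bonnet's reduction from $3$-SAT to treewidth has linear size~\cite{Bon24}. Replacing the exponent in Theorem~\ref{thm:main} by $O(k^{1-\varepsilon})$ for all the classes covered would therefore solve $m$-clause $3$-SAT in time $2^{O(m^{1-\varepsilon})}$. Barring such an algorithm, the power of $k$ in the exponent is optimal.

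We do not obtain a strictly single-exponential bound. One logarithmic factor pays for choosing a vertex from a polynomial list, and the other is the depth of the balanced recursion.

Theorem~\ref{thm:main} also does not cover planar or chordal base components. By Theorem~\ref{thm:general}, an enumerator with $\lambda(p)=2^{O(p\log p)}$ would give the same running time for either class. We leave the existence of these enumerators open.

\end{document}
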